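# Two cells away from zero-sum: the worst-case and smoothed complexity of low-rank games

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rank of a bimatrix game $(A,B)$ is the rank of $A+B$. We prove three main results.

1. Finding a Nash equilibrium is PPAD-complete in win-lose games in which every cell has exactly one winner, except for two cells in which both players lose. With payoffs $\pm1$, these games have rank two.
2. A symmetric equilibrium of $(S,S^\top)$ can be found in polynomial time if $S+S^\top$ has at most one positive eigenvalue, whatever its rank. With two positive eigenvalues the problem is PPAD-complete, already at rank two.
3. For every fixed rank, after a small rank-preserving Gaussian perturbation, all exact equilibria can be listed in expected polynomial time.

## 1. Introduction

### Previous results

Finding an equilibrium of a bimatrix game is PPAD-complete [P, DGP, CDT], even for win-lose games [AKV]. Zero-sum games, which have rank zero, are solved by linear programming. Kannan and Theobald [KT] introduced the rank hierarchy and gave an FPTAS for every fixed rank. The following was known about exact equilibria.

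- Rank one is solvable in polynomial time (Adsul, Garg, Mehta, Sohoni and von Stengel [AGMSS]). So is the symmetric-equilibrium problem in symmetric games of rank one (Mehta, Vazirani and Yazdanbod [MVY]).
- Mehta [M] proved PPAD-hardness for rank at least three, and for symmetric games of rank at least six. Her games use exponentially large numbers.
- Mehta left open rank two and symmetric ranks two to five; the latter question is repeated in [MVY]. According to [AGMSS], Chen and Paparas claimed hardness for rank two in 2019. I know of no published proof, and I claim no priority for that bare statement. Through the standard symmetrization it would give symmetric rank four.
- Rank-one games can have exponentially many equilibria. The authors of [AGMSS] ask whether this number becomes polynomial under smoothed analysis, and whether the equilibria can be listed in output-polynomial time.

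### New results

A **$k$-defect game** has payoffs in $\{-1,+1\}$ and is zero-sum except in $k$ cells, in distinct rows and columns, where both players receive $-1$. Its rank is $k$.

**Theorem 1.** *Finding a Nash equilibrium of a 2-defect game is PPAD-complete.*

The number two is optimal unless PPAD is solvable in polynomial time, since 1-defect games have rank one. Under the same assumption, the theorem excludes pseudo-polynomial algorithms for rank two.

**Theorem 2.** *Consider the problem of finding a symmetric equilibrium of $(S,S^\top)$, where $S$ is rational.*

*(a) It is solvable in polynomial time if $S+S^\top$ has at most one positive eigenvalue.*

*(b) It is PPAD-complete for $S=K+\operatorname{diag}(1,1,0,\dots,0)$ with $K^\top=-K$. For all fixed $p\ge2$ and $q\ge0$, it is PPAD-complete when $S+S^\top$ has exactly $p$ positive and $q$ negative eigenvalues.*

Theorems 1 and 2 settle every rank left open in [M] and [MVY]. They also show that the threshold is set by the number of positive eigenvalues.

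For smoothed analysis in the sense of Spielman and Teng [ST], independent noise on both matrices would destroy the rank. We therefore perturb $A$ and keep $A+B$ fixed. As in [ST], running time in the next theorem counts arithmetic operations and comparisons.

**Theorem 3.** *Let $\bar A,R\in[-1,1]^{m\times n}$, let $k=\operatorname{rank}R\ge1$, and let $N=\max(m,n)\ge2$ and $0<\sigma\le1$. Put*
$$A=\bar A+\sigma G,\qquad B=R-A,$$
*where $G$ has independent standard Gaussian entries. The expected number of Nash equilibria of $(A,B)$ is at most $(CN^{10}/\sigma^2)^k$, for an absolute constant $C$. A deterministic algorithm lists all of them, almost surely, in expected time $(N/\sigma)^{O(k)}$.*

An exponent linear in $k$ is necessary (Section 4.4). Without a rank bound, noise of inverse-polynomial size does not make even one equilibrium easy to find, because inverse-polynomial approximation is PPAD-hard [CDT]. Without noise, enumeration is hard already at rank one.

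**Theorem 4.** *For 1-defect games, deciding whether the equilibrium set is connected is coNP-hard, and counting its components is #P-hard. Unless P = NP, the maximal product sets of equilibria (the maximal Nash subsets), each described by its best-response constraints, cannot be listed in output-polynomial time.*

### Tools and notation

A *linear circuit* has rational constants and gates for addition, maximum, and multiplication by a rational constant. Besides standard linear programming, we use three published results.

- Finding an exact fixed point of a map $[0,1]^2\to[0,1]^2$ given by a linear circuit is PPAD-hard [M].
- Finding an equilibrium of a bimatrix game, or a symmetric equilibrium of a symmetric one, is in PPAD [P, MT].
- Rational convex quadratic programs can be solved exactly in polynomial time [KTK].

We write $\Delta_n$ for the probability simplex, $\mathbf 1$ for an all-ones vector, $e_i$ for a unit vector, and $[a]_+=\max(a,0)$. The tent map is $\tau(s)=\min(2s,2-2s)$.

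## 2. Games with one or two defects

Following [M], we evaluate a circuit by a linear program with geometrically decreasing weights. The new step is to make this program an unweighted fractional set cover. Such a program is already a win-lose zero-sum game, and feeding one output back to one input changes only one cell. For related encodings of linear programs by positive ones, see [TX, PW].

### 2.1 A normal form

A *simple circuit* with input $\lambda\in[0,1]^k$ is a sequence $z_i=[\ell_i]_+$, for $1\le i\le L$ with $L>2k$, such that:

- $\ell_j=1-\lambda_j$ for $j\le k$, and $\ell_{k+1}=1$;
- each later $\ell_i$ is $z_a+z_b$, $z_a-z_b$ or $z_a/2$, where $a,b<i$ and $a=b$ is allowed;
- all $z_i$ lie in $[0,1]$ for every input.

Its output consists of the last $k$ gates.

**Lemma 5.** *Given a linear circuit for $F:[0,1]^k\to[0,1]^k$, one can construct in polynomial time a simple circuit with the same fixed points.*

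*Proof.* Let the circuit have $s$ gates, and let $D$ be the product of the denominators of its constants. Scaling gate $i$ by $D^i$ gives a polynomial-size circuit for $D^sF$ with integer constants. Take the least $a\ge0$ with $2^a\ge D^s$, and put
$$H(\lambda)=(2^a-D^s)\lambda+D^sF(\lambda).$$
Then $2^{-a}H$ maps the cube to itself and has the same fixed points as $F$. By repeated doubling, $H$ has a polynomial-size circuit that uses only the constant $1$, addition, negation and maximum.

Represent each value as $p-q$ with $p,q\ge0$. Addition and negation are immediate, and
$$\max(p-q,\;p'-q')=\big(p'+[(p+q')-(p'+q)]_+\big)-q'.$$
Since $H\ge0$, each output equals $[p-q]_+$. Thus $H$ is computed from $\lambda$ and $1$ by $b$ gates of the forms $u+v$ and $[u-v]_+$. We may pad the circuit so that $b\ge a$. All its values lie in $[0,2^b]$.

These gates are positively homogeneous. Run them on $2^{-b}\lambda$ and $2^{-b}$, obtained by repeatedly halving $\lambda_j=[z_{k+1}-z_j]_+$ and $1$. Double the outputs $b-a$ times and copy them to the last $k$ gates. The result is a simple circuit for $2^{-a}H$. ∎

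### 2.2 Evaluation by fractional set cover

Let $z^*(\lambda)$ be the vector of gate values of a simple circuit.

**Lemma 6.** *One can construct in polynomial time a $0/1$ matrix $A$ with no zero column such that the program*
$$\mathrm{LP}(\lambda):\qquad\min\ \mathbf 1^\top\xi\quad\text{subject to}\quad A^\top\xi\ge\mathbf 1-\sum_{j\le k}\lambda_je_j,\quad\xi\ge0$$
*has the following properties. Its variables include $z_1,\dots,z_L$. For $j\le k$, its $j$-th constraint is $z_j\ge1-\lambda_j$. For every $\lambda\in[0,1]^k$, every optimal solution has $z=z^*(\lambda)$.*

*Proof.* **Step 1: a robust system of inequalities.** Take nonnegative variables $z_i,r_i,t_i$ for $i\le L$, and require
$$z_j\ge1-\lambda_j\quad(j\le k),\qquad z_{k+1}\ge1.\tag{1}$$
For each later gate, according to its type, require
$$z_i\ge z_a+z_b,\qquad z_i+z_b\ge z_a,\qquad\text{or}\qquad2z_i\ge z_a.\tag{2}$$
For all $i\le L$, with the term $t_{L+1}$ omitted, require
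$$9r_i\ge z_i,\qquad9t_i\ge r_i+t_{i+1}.\tag{3}$$

The *intended solution* has $z=z^*$ and equality in (3). In it, all variables and all right-hand sides are at most $1$, and $t_1$ equals $t_1^*=\frac19\sum_i9^{-i}z_i^*$.

Let $\varepsilon\ge0$. Suppose a nonnegative point satisfies (1) and violates each inequality in (2) and (3) by at most $2\varepsilon$. Put $d_i=z_i-z_i^*$. We claim that
$$t_1\ge t_1^*+\frac1{18}\sum_i9^{-i}|d_i|-\frac\varepsilon3.\tag{4}$$

Indeed, $z_i\ge[\ell_i(z)]_+-2\varepsilon$, so $[-d_i]_+\le2\sum_{a<i}|d_a|+2\varepsilon$. Therefore
$$d_i=|d_i|-2[-d_i]_+\ge|d_i|-4\sum_{a<i}|d_a|-4\varepsilon.$$
Since $\sum_{i>a}9^{-i}\le9^{-a}/8$, summing gives
$$\sum_i9^{-i}d_i\ge\frac12\sum_i9^{-i}|d_i|-\frac\varepsilon2.$$
From (3),
$$t_1\ge\sum_i9^{-i}(r_i-2\varepsilon)\ge\frac19\sum_i9^{-i}z_i-\frac{5\varepsilon}{18}.$$
The last two displays prove (4).

**Step 2: covering constraints.** We add variables and partition all variables except $t_1$ into *groups*. For each group we impose the constraint that its sum is at least $1$. We also keep the constraints (1).

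Each variable $v\ne t_1$ of Step 1 forms a group $\{v,\bar v\}$ with a new variable $\bar v$.

Every inequality in (2) and (3) can be written as
$$p_1+\dots+p_g\ge q_1+\dots+q_h,$$
where the terms are variables, possibly repeated, $h\le2$, and no $q_b$ is $t_1$. For this inequality, create new groups $\{p_a',\bar p_a'\}$ for $a\le g$, and one new group $\{q_1',\dots,q_h',o\}$. Replace the inequality by
$$p_a+\bar p_a'\ge1\ \ (a\le g),\qquad q_b'+\bar q_b\ge1\ \ (b\le h),\qquad\sum_ap_a'+o\ge1.\tag{5}$$
All coefficients are now $0$ or $1$. This defines $A$.

Let $\Gamma$ be the number of groups. Extend the intended solution by setting $p_a'=p_a$ and $q_b'=q_b$, and making every group sum equal to $1$. This gives a feasible point of cost $\Gamma+t_1^*$.

Now take any feasible point. The *excess* of a group is its sum minus $1$. Let $\varepsilon(v)\ge0$ be the excess of the group containing $v$, and let $\varepsilon$ be the total excess of all groups. The constraints (5) say that
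$$p_a\ge p_a'-\varepsilon(p_a'),\qquad q_b'\ge q_b-\varepsilon(q_b),\qquad\sum_ap_a'\ge\sum_bq_b'-\varepsilon(o).$$
Each group occurs at most twice here, so $\sum_ap_a\ge\sum_bq_b-2\varepsilon$. By (4), the cost of the point is
$$\Gamma+\varepsilon+t_1\ \ge\ \Gamma+t_1^*+\frac{2\varepsilon}3+\frac1{18}\sum_i9^{-i}|d_i|.$$
Hence every optimal solution has $d=0$. ∎

### 2.3 Closing the loop

**Proposition 7.** *From a linear circuit $F:[0,1]^k\to[0,1]^k$ one can construct in polynomial time a $k$-defect game, together with a polynomial-time map from its equilibria onto the fixed points of $F$. Each fibre of this map is a product of two polytopes.*

*Proof.* By Lemma 5, we may assume that $F$ is given by a simple circuit. Take $A$ from Lemma 6. Let $E$ have a $1$ in row $z_{L-k+j}$ and column $j$ for each $j\le k$, and zeros elsewhere. The matrix $A$ vanishes in these $k$ cells. Therefore
$$\big(\,2A-\mathbf 1\mathbf 1^\top,\ \ \mathbf 1\mathbf 1^\top-2(A+E)\,\big)$$
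is a $k$-defect game. In it, the row player maximizes $x^\top Ay$ and the column player minimizes $x^\top(A+E)y$.

Let $(x,y)$ be an equilibrium. Since $A$ has no zero column, $u=\max_i(Ay)_i$ is positive. Also
$$w=\min_j\big((A+E)^\top x\big)_j=x^\top(A+E)y\ge x^\top Ay=u>0.$$
Put $\xi=x/w$ and $\zeta=y/u$. Let $\lambda_j$ be the $z_{L-k+j}$-coordinate of $\xi$, so that $E^\top\xi=\sum_j\lambda_je_j$. The best-response conditions become
$$\begin{aligned}A\zeta&\le\mathbf 1,&&\text{with equality on }\operatorname{supp}\xi,\\A^\top\xi&\ge\mathbf 1-\textstyle\sum_j\lambda_je_j,&&\text{with equality on }\operatorname{supp}\zeta.\end{aligned}\tag{6}$$
By complementary slackness, $\xi$ and $\zeta$ are optimal for $\mathrm{LP}(\lambda)$ and its dual. All right-hand sides of $\mathrm{LP}(\lambda)$ are at most $1$, so optimality forces $\xi\le\mathbf 1$. Thus $\lambda\in[0,1]^k$, and Lemma 6 gives $\lambda=F(\lambda)$.

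Conversely, let $\lambda$ be a fixed point, and let $(\xi,\zeta)$ be any optimal primal-dual pair for $\mathrm{LP}(\lambda)$. By Lemma 6, the output coordinates of $\xi$ equal $\lambda$. Divide both vectors by their common positive objective value. By (6), the result is an equilibrium that maps to $\lambda$. So the fibre over $\lambda$ is the product of the two optimal faces, rescaled. ∎

**Proof of Theorem 1.** Apply Proposition 7 with $k=2$ to the PPAD-hard fixed-point problem of [M]. ∎

**Proof of Theorem 4.** Let $\varphi$ be a Boolean formula in $d$ variables. Extend it to $[0,1]^d$ using $\min$, $\max$ and $1-x$. Put $g_0=\lambda$ and $g_j=\tau(g_{j-1})$.

Every point of $(0,1)$ has one $\tau$-preimage in $(0,\frac12)$ and one in $(\frac12,1)$. Hence the equation $g_d=\frac12$ has exactly one solution $\lambda$ for each of the $2^d$ sign patterns of $g_0-\frac12,\dots,g_{d-1}-\frac12$. At these solutions all $g_j$ are multiples of $2^{-d-1}$, so the numbers
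$$b_j=\min\big(1,\,[2^{d+1}(g_{j-1}-\tfrac12)]_+\big),\qquad j=1,\dots,d,$$
are the bits of the sign pattern. Define
$$F(\lambda)=\big[\lambda-|g_d-\tfrac12|-(1-\varphi(b))\big]_+.$$
Its fixed points are $0$ and one further point for each satisfying assignment.

By Proposition 7, the equilibrium set of the corresponding 1-defect game is a disjoint union of $1+\#\mathrm{SAT}(\varphi)$ nonempty products of polytopes. These are both its components and its maximal Nash subsets. This proves the two hardness statements.

If $\varphi$ is unsatisfiable, the list of maximal Nash subsets has a single entry, of polynomial size. Running an output-polynomial listing algorithm for polynomially many steps would therefore decide satisfiability. ∎

## 3. Symmetric games

For a polytope $Z$, the problem $\mathrm{VI}(Z,M,q)$ asks for $z\in Z$ such that
$$(z'-z)^\top(Mz+q)\le0\qquad\text{for all }z'\in Z.$$
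We call $Mz+q$ its *field*. Symmetric equilibria are the solutions for $Z=\Delta_n$, $M=S$, $q=0$. Bimatrix equilibria are the solutions for
$$Z=\Delta_m\times\Delta_n,\qquad M=\begin{pmatrix}0&A\\B^\top&0\end{pmatrix},\qquad q=0.$$
In these two cases put $\operatorname{gap}(z)=\max_{z'\in Z}(z'-z)^\top Mz$. The following rounding fact is standard.

**Lemma 8.** *In both cases there is an efficiently computable $\varepsilon_0>0$, of polynomial bit length, such that any rational $z\in Z$ with $\operatorname{gap}(z)\le\varepsilon_0$ can be turned into an exact solution in polynomial time.*

*Proof.* Let $r_i$ be the largest entry of $Mz$ in the simplex block containing $i$, minus $(Mz)_i$. Then $\operatorname{gap}(z)=\sum_iz_ir_i$. Put $I=\{i:r_i\le\sqrt{\varepsilon_0}\}$, so that $z_i\le\sqrt{\varepsilon_0}$ for $i\notin I$.

Consider the linear program with variables $z'\in Z$, one number $v$ per block, and $\delta\ge0$. It minimizes $\delta$ subject to
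$$r_i':=v_{\mathrm{block}(i)}-(Mz')_i\ge0\ \ (\text{all }i),\qquad r_i'\le\delta\ \ (i\in I),\qquad z_i'\le\delta\ \ (i\notin I).$$
Its optimum is at most $\sqrt{\varepsilon_0}$. Its size is polynomial in that of $M$, uniformly in $I$, so a nonzero optimum is at least $2^{-\mathrm{poly}}$. For suitable $\varepsilon_0$ the optimum is therefore zero, and an optimal $z'$ is an exact solution. ∎

### 3.1 One positive eigenvalue

As in [AGMSS, MVY], we bisect on one parameter. Here each step solves a convex quadratic program, which absorbs any number of negative eigenvalues.

**Proof of Theorem 2(a).** Symmetric Gaussian elimination gives, in polynomial time, a rational decomposition $\frac12(S+S^\top)=\sum_id_ia_ia_i^\top$ with linearly independent vectors $a_i$. By Sylvester's law of inertia, at most one $d_i$ is positive. Hence
$$S=S_0+ba^\top,$$
with rational $a,b,S_0$ and $x^\top S_0x\le0$ for all $x$. For $\lambda\in\mathbb R$ and $x\in\Delta_n$, define
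$$\gamma_\lambda(x)=\max_i(S_0x+\lambda b)_i-x^\top(S_0x+\lambda b).$$
This function is nonnegative and convex in $x$, and it is $2\|b\|_\infty$-Lipschitz in $\lambda$. Its minimum over $x$ is zero, because the symmetric game with matrix $S_0+\lambda b\mathbf 1^\top$ has a symmetric equilibrium. For rational $\lambda$, convex quadratic programming finds a zero exactly.

Maintain $\lambda^-\le\lambda^+$ and zeros $x^\pm$ of $\gamma_{\lambda^\pm}$ such that
$$a^\top x^-\ge\lambda^-,\qquad a^\top x^+\le\lambda^+.$$
Initially, $\lambda^-$ and $\lambda^+$ are the smallest and largest entries of $a$. At each step compute a zero at the midpoint, and replace an endpoint whose inequality it satisfies.

Once $\lambda^+-\lambda^-\le\delta$, take a convex combination $(x,\lambda)$ of $(x^-,\lambda^-)$ and $(x^+,\lambda^+)$ with $a^\top x=\lambda$. Then $Sx=S_0x+\lambda b$, and convexity gives
$$\operatorname{gap}(x)=\gamma_\lambda(x)\le\max\{\gamma_\lambda(x^-),\gamma_\lambda(x^+)\}\le2\|b\|_\infty\delta.$$
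After polynomially many steps, Lemma 8 applies. ∎

### 3.2 Linear constraints cost no rank

**Lemma 9.** *Let $Z=\{z\ge0:Gz\le h\}\subseteq[0,1]^d$ be nonempty, and let all data be rational. Then $\mathrm{VI}(Z,M,q)$ reduces in polynomial time to finding a symmetric equilibrium of a game with $S+S^\top=(M+M^\top)\oplus0$.*

*Proof.* Put $\alpha=3d$ and $\Phi=\alpha\max_{i,j}|M_{ij}|+\|q\|_\infty$. By Cramer's rule, we can compute $\beta>0$ of polynomial bit length with the following property: whenever $\|f\|_\infty\le\Phi$, the program $\max_{z\in Z}f^\top z$ has an optimal dual solution $\mu^*\ge0$ with $\mathbf 1^\top\mu^*\le\beta/3$. Define a simplex and a field by
$$T=\{(z,\mu)\ge0:\mathbf 1^\top z/\alpha+\mathbf 1^\top\mu/\beta\le1\},\qquad\Psi(z,\mu)=(Mz+q-G^\top\mu,\ Gz-h).$$

Let $\omega=(z,\mu)$ solve the variational inequality for $\Psi$ on $T$. Put
$$\theta=\omega^\top\Psi(\omega)=\max_{\omega'\in T}\omega'^\top\Psi(\omega)\ge0.$$
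Let $f=Mz+q$, so $\|f\|_\infty\le\Phi$. Choose an optimal primal-dual pair $\omega^*=(z^*,\mu^*)$ for $f$ as above. Then $\omega^*\in\frac23T$. The vector $\Psi^*=(f-G^\top\mu^*,\,Gz^*-h)$ satisfies $\Psi^*\le0$ and $\omega^{*\top}\Psi^*=0$. Moreover,
$$\Psi(\omega)-\Psi^*=\big(-G^\top(\mu-\mu^*),\ G(z-z^*)\big).$$
It follows that
$$0=(\omega-\omega^*)^\top(\Psi(\omega)-\Psi^*)=\theta-\omega^{*\top}\Psi(\omega)-\omega^\top\Psi^*\ge\theta/3.$$
Thus $\theta=0$, and hence $\Psi(\omega)\le0$. These two facts are the optimality conditions saying that $z\in Z$ maximizes $f^\top z'$ over $Z$. So $z$ solves $\mathrm{VI}(Z,M,q)$.

It remains to express the problem on $T$ as a game. Write $\Psi(\omega)=\hat M\omega+\hat q$, and let $D$ be diagonal with entries $\alpha$ on $z$ and $\beta$ on $\mu$. Put $M'=D\hat MD$, $q'=D\hat q$, and
$$S=\frac1{\alpha^2}\begin{pmatrix}M'+q'\mathbf 1^\top-\mathbf 1q'^\top&q'\\-q'^\top&0\end{pmatrix}.$$
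Index the last strategy by $0$. For a mixed strategy $x=(x',x_0)$,
$$(Sx)_i-(Sx)_0=\alpha^{-2}\big(D\Psi(Dx')\big)_i.$$
So $x$ is a symmetric equilibrium exactly when $Dx'$ solves the problem on $T$. Finally, $S+S^\top=(M+M^\top)\oplus0$. ∎

Lemma 9 extends Theorem 2(a) to all such variational inequalities in which $M+M^\top$ has at most one positive eigenvalue. Rank-one bimatrix games are a special case.

### 3.3 Removing negative eigenvalues

For a rank-two bimatrix game, $M+M^\top$ has two positive and two negative eigenvalues. We replace the negative ones by linear constraints. For this we use a small, exponentially accurate polyhedral description of a parabola. The idea of such approximations is due to Ben-Tal and Nemirovski [BN]; the tent-map formula is the one used by Yarotsky [Y].

**Lemma 10.** *For $s\in[0,1]$ and an integer $\ell\ge1$, consider the linear constraints*
$$g_0=s,\qquad0\le g_j\le\min(2g_{j-1},\,2-2g_{j-1})\quad(1\le j\le\ell),\qquad t=s-\sum_{j=1}^\ell4^{-j}g_j.\tag{7}$$
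*Every solution has $s^2\le t\le1$, and some solution has $t\le s^2+4^{-\ell}$.*

*Proof.* Let $\psi(s)=s-s^2$. Then $4\psi(s)=\tau(s)+\psi(\tau(s))$, and $g+\psi(g)$ is increasing on $[0,1]$. Hence $4\psi(g_{j-1})\ge g_j+\psi(g_j)$, with equality if $g_j=\tau(g_{j-1})$. Iterating gives $t\ge s^2+4^{-\ell}\psi(g_\ell)$, with equality if $g_j=\tau(g_{j-1})$ for all $j$. Also $t\le s\le1$. ∎

**Proof of Theorem 2(b).** Take a 2-defect game. Halve its payoffs and permute its strategies so that $A+B=-e_1e_1^\top-e_2e_2^\top$. Let $Z_0=\Delta_m\times\Delta_n$, and put
$$M_0=\begin{pmatrix}0&A\\B^\top&0\end{pmatrix},\qquad K_0=\tfrac12(M_0-M_0^\top).$$
For $z=(x,y)\in Z_0$ and $i=1,2$, define
$$w_i=\tfrac12(1+x_i-y_i),\qquad s_i=\tfrac12(x_i+y_i).\tag{8}$$
Direct expansion shows that, for $z,\tilde z\in Z_0$,
$$(\tilde z-z)^\top M_0z=(\tilde z-z)^\top K_0z+\sum_{i=1}^2\big[(\tilde w_i-w_i)(w_i-\tfrac12)-(\tilde s_i-s_i)s_i\big].\tag{9}$$

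Let $Z$ be the polytope of all $(z,w,s,g,t)$ that satisfy $z\in Z_0$, the equations (8), and one copy of (7) for each $s_i$. All its coordinates lie in $[0,1]$. Consider the field on $Z$ that equals

- $K_0z$ on the coordinates $z$,
- $w_i-\frac12$ on the coordinate $w_i$,
- $-\frac12$ on the coordinate $t_i$,
- $0$ elsewhere.

Its matrix is $K_0\oplus I_2\oplus0$. Lemma 9 therefore reduces this variational inequality to a symmetric game which, after reordering, has the form $K+\operatorname{diag}(1,1,0,\dots,0)$ with $K$ skew-symmetric.

Let $(z,w,s,g,t)$ be a solution. Take any $\tilde z\in Z_0$, and put $\theta=2^{-\ell}$ and $z'=z+\theta(\tilde z-z)$. By Lemma 10, $z'$ extends to a point of $Z$ with
$$t_i'-t_i\le s_i'^2+4^{-\ell}-s_i^2\le2\theta(\tilde s_i-s_i)s_i+2\theta^2.$$
Test the variational inequality against this point and use (9):
$$0\ge\theta(\tilde z-z)^\top K_0z+\theta\sum_i(\tilde w_i-w_i)(w_i-\tfrac12)-\tfrac12\sum_i(t_i'-t_i)\ge\theta(\tilde z-z)^\top M_0z-2\theta^2.$$
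Thus $\operatorname{gap}(z)\le2^{1-\ell}$. For a polynomially large $\ell$, Lemma 8 recovers an exact equilibrium of the 2-defect game. Theorem 1 now gives the first assertion.

For general $(p,q)$, add $p-2+q$ new strategies. Fix $H>1+\max|S_{ij}|$, and set $S_{ij}=H=-S_{ji}$ for old $i$ and new $j$. Let the block of new strategies be diagonal, with $p-2$ entries $+1$ and $q$ entries $-1$. The new strategies are strictly dominated, and $S+S^\top$ has the required eigenvalue counts. ∎

## 4. Smoothed complexity

Throughout this section, $A=\bar A+\sigma G$ is as in Theorem 3.

### 4.1 Optimal bases

A *basis* is a pair $b=(I,J)$ of a row set and a column set with $|I|=|J|\ge1$. There are at most $4^N$ bases. We say that $b$ is *optimal for* $c\in\mathbb R^n$ if there are $x\in\Delta_m$ supported in $I$, $y\in\Delta_n$ supported in $J$, and numbers $u,w$ such that
$$Ay\le u\mathbf 1\ \text{ with equality on }I,\qquad A^\top x-c\ge w\mathbf 1\ \text{ with equality on }J.\tag{10}$$
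In that case $(x,y)$ is a saddle point of the zero-sum game $A-\mathbf 1c^\top$. The basis has *margin* $\gamma$ if, in addition, $x_i\ge\gamma$ for $i\in I$ and $(A^\top x-c)_j\ge w+\gamma$ for $j\notin J$.

Call a matrix $M$ *generic* if, for every basis $(I,J)$, the system $M_{IJ}y=u\mathbf 1$, $\mathbf 1^\top y=1$ has a unique solution $(y,u)$, with no zero coordinate in $y$ and with $M_{iJ}y\ne u$ for all $i\notin I$. These conditions say that finitely many polynomials do not vanish at $M$. None of the polynomials is identically zero: take $M_{IJ}$ to be the identity and all other entries zero. So a random matrix with a density is almost surely generic.

If $M$ is generic and $y$ is a mixed strategy, then at most $|\operatorname{supp}y|$ entries of $My$ share any one value. This has two consequences.

**(G1)** *For each fixed $c$, almost surely at most one basis is optimal for $c$.*

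Indeed, $A$ and $(A-\mathbf 1c^\top)^\top$ are almost surely generic. Then in (10) the supports and the sets of tight inequalities are exactly $I$ and $J$. Saddle points of a zero-sum game are interchangeable, so any two optimal bases contain each other.

**(G2)** *Almost surely, every equilibrium $(x,y)$ of $(A,B)$ is determined by its pair of supports, and this pair is a basis optimal for $c=R^\top x$.*

Genericity of $A$ and $B^\top$ gives supports of equal size, and they determine $x$ and $y$. The best-response conditions are (10), since $A^\top x-R^\top x=-B^\top x$.

### 4.2 A shadow bound with several parameters

The shadow bounds of [ST, DH] concern two-dimensional projections, and hence one-parameter families of objectives. We need the following bound for $k$ parameters.

**Theorem 11.** *Fix $V\in[-1,1]^{n\times k}$ with $1\le k\le2N$, and fix $\rho\ge1$. Call a basis* relevant *if it is optimal for $V\lambda$ for some $\lambda\in[-\rho,\rho]^k$. The expected number of relevant bases is at most $(C\rho N^{10}/\sigma^2)^k$, for an absolute constant $C$.*

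The proof has three steps. At the cost of a factor two, we restrict attention to bases that have a margin. Such a basis stays optimal on an ellipsoid of parameters. We then show that, on average, this ellipsoid is not too small.

*Proof.* Put
$$\eta=\frac\sigma{100N^3},\qquad\gamma=\frac\eta{2N},\qquad r=\frac\gamma{30N^2}=\frac\sigma{6000N^6}.$$
Let $\mathcal G$ be the event $\|A-\bar A\|_F\le4N\sigma$. Markov's inequality applied to $\exp(\|G\|_F^2/4)$ gives
$$\Pr(\mathcal G^c)\le2^{N^2/2}e^{-4N^2}\le4^{-N}.$$
So $\mathcal G^c$ contributes at most $1$ to the expected count. On $\mathcal G$, all $|A_{ij}|\le5N$.

**Step 1: creating a margin.** Call $b$ *deep* if all $|A_{ij}|\le6N$ and $b$ is optimal with margin $\gamma$ for $V\lambda$, for some $\lambda\in[-\rho,\rho]^k$. We claim that
$$\Pr(b\text{ is relevant and }\mathcal G\text{ holds})\le2\Pr(b\text{ is deep}).\tag{11}$$

Fix $b=(I,J)$ and let $s=|I|$. Let $\bar a$ be the mean of the rows $A_i$ with $i\in I$. Define an affine map $A\mapsto A'$ by
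$$A_i'=A_i+\eta(A_i-\bar a)+\eta\mathbf 1_{J^c}^\top\qquad(i\in I),$$
leaving the other rows unchanged. This map is a bijection with Jacobian $(1+\eta)^{(s-1)n}\ge1$.

Suppose that $(x,y,u,w)$ satisfies (10) for $A$ and $c$. Put $x'=(x+\eta\mathbf 1_I/s)/(1+\eta)$. Then
$$A'y=Ay,\qquad A'^\top x'=A^\top x+\eta\mathbf 1_{J^c}.$$
Hence, for the matrix $A'$, the basis $b$ is optimal for the same $c$ with margin $\gamma$.

On $\mathcal G$, each entry moves by at most $11N\eta$. Thus all $|A_{ij}'|\le6N$, and $\|A'-A\|_F\le\delta:=0.11\,\sigma/N$. The Gaussian density $f$ of the random matrix therefore satisfies
$$\frac{f(A)}{f(A')}\le\exp\frac{8N\sigma\delta+\delta^2}{2\sigma^2}<2.$$
Changing variables from $A$ to $A'$ proves (11).

**Step 2: an ellipsoid of parameters.** Fix $i_0\in I$ and $j_0\in J$. Put $I'=I\setminus\{i_0\}$ and $J'=J\setminus\{j_0\}$, and define
$$Q_{ij}=A_{ij}-A_{ij_0}-A_{i_0j}+A_{i_0j_0}\qquad(i\in I',\ j\in J').$$
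Almost surely $Q$ is invertible. Let $\tilde V$ have rows $V_j-V_{j_0}$ for $j\in J'$, and put
$$W=Q^{-\top}\tilde V,\qquad D_b=\det(I_k+W^\top W)^{1/2}.$$
For $s=1$, the matrices $Q$ and $W$ are empty and $D_b=1$.

Given $\mathbf 1^\top x=1$, the equalities on $J$ in (10) are equivalent to
$$(Q^\top x_{I'})_j+A_{i_0j}-A_{i_0j_0}=c_j-c_{j_0}\qquad(j\in J').$$
So if $c=V\lambda$ and $\lambda$ changes by $h$, these equalities are preserved by changing $x_{I'}$ by $Wh$ and adjusting $x_{i_0}$ and $w$.

Suppose that $\|h\|_2^2+\|Wh\|_2^2\le r^2$ and all $|A_{ij}|\le6N$. Then $x$ changes by at most $2\sqrt N\,r\le\gamma$ in $\ell_1$ norm. Each entry of $A^\top x-c$ changes by at most
$$12N^{3/2}r+\sqrt k\,r\le14N^2r\le\gamma/2.$$
A margin of $\gamma$ absorbs these changes, and $y$ does not change.

A deep basis is therefore optimal throughout an ellipsoid in $\Lambda=[-2\rho,2\rho]^k$. A ball of radius $r$ contains a cube of side $2r/\sqrt k$, so this ellipsoid has volume at least $(2r/\sqrt k)^k/D_b$. Writing $O_b(\lambda)$ for the event that $b$ is optimal for $V\lambda$, we obtain
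$$\Pr(b\text{ is deep})\le\Big(\frac{\sqrt k}{2r}\Big)^k\int_\Lambda\mathbb E\big[D_b\,1_{O_b(\lambda)}\big]\,d\lambda.\tag{12}$$

**Step 3: conditioning on optimality.** We show that, for each fixed $\lambda$,
$$\mathbb E\big[D_b\,1_{O_b(\lambda)}\big]\le(6N^3/\sigma)^k\,\Pr(O_b(\lambda)).\tag{13}$$
We use a change of variables in the spirit of the one in [ST].

Let $M=A-\mathbf 1(V\lambda)^\top$. Its entries are independent Gaussians of variance $\sigma^2$, and it gives the same matrix $Q$ as $A$ does. When $Q$ is invertible, there are unique $x\in\mathbb R^I$, $y\in\mathbb R^J$ and $w\in\mathbb R$ with
$$\mathbf 1^\top x=\mathbf 1^\top y=1,\qquad M_{IJ}y=w\mathbf 1,\qquad M_{IJ}^\top x=w\mathbf 1.$$
The block is recovered from these data by
$$M_{IJ}=w\mathbf 1\mathbf 1^\top+\sum_{i\in I',\,j\in J'}Q_{ij}\,(e_i-x_i\mathbf 1)(e_j-y_j\mathbf 1)^\top.\tag{14}$$

The map $(Q,x_{I'},y_{J'},w)\mapsto M_{IJ}$ has Jacobian $(\det Q)^2$ in absolute value. To see this, use the volume-preserving linear coordinates on $M_{IJ}$ consisting of $Q$ and
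$$(M_{ij_0}-M_{i_0j_0})_{i\in I'}=-Qy_{J'},\qquad(M_{i_0j}-M_{i_0j_0})_{j\in J'}=-Q^\top x_{I'},\qquad M_{i_0j_0}=w+x_{I'}^\top Qy_{J'}.$$
In these coordinates the derivative is block triangular, with diagonal blocks the identity, $-Q$, $-Q^\top$ and $1$.

The event $O_b(\lambda)$ says that $x,y\ge0$, that $M_{iJ}y\le w$ for $i\notin I$, and that $x^\top M_{Ij}\ge w$ for $j\notin J$. It depends only on $x,y,w$ and the entries outside $I\times J$. Condition on values of these for which the event holds.

The conditional density of $Q$ is proportional to $(\det Q)^2\nu(Q)$. Here $\nu$ is the Gaussian density obtained by substituting (14) into the density of $M_{IJ}$ and normalizing. Under $\nu$, the variance of $Q_{ij}$ given all other entries of $Q$ is
$$\frac{\sigma^2}{\|e_i-x_i\mathbf 1\|_2^2\,\|e_j-y_j\mathbf 1\|_2^2}\ge\frac{\sigma^2}{N^2},$$
because $x_i,y_j\in[0,1]$.

Let $Q'$ be a square submatrix of $Q$, and obtain $Q''$ from it by deleting row $i$ and column $j$. The determinant of $Q'$ is affine in $Q_{ij}$, with slope $\pm\det Q''$. Hence
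$$\mathbb E_\nu(\det Q')^2\ge(\sigma/N)^2\,\mathbb E_\nu(\det Q'')^2.$$
By Jacobi's identity, every minor of $Q^{-1}$ of order $t$ equals $\pm\det Q^\circ/\det Q$, where $Q^\circ$ is obtained from $Q$ by deleting $t$ rows and $t$ columns. Its conditional second moment is therefore
$$\frac{\mathbb E_\nu(\det Q^\circ)^2}{\mathbb E_\nu(\det Q)^2}\le(N/\sigma)^{2t}.$$

Let $\wedge^tX$ denote the matrix of minors of $X$ of order $t$. We have $\|\tilde V\|_{\rm op}\le2\sqrt{Nk}\le3N$. By the Cauchy–Binet formula,
$$D_b^2=\sum_{t=0}^k\|\wedge^tW\|_F^2\le\sum_{t=0}^k(3N)^{2t}\,\|\wedge^tQ^{-1}\|_F^2.$$
The matrix $Q^{-1}$ has at most $N^{2t}$ minors of order $t$. So the conditional expectation of $D_b^2$ is at most
$$\sum_{t=0}^k(3N^3/\sigma)^{2t}\le(6N^3/\sigma)^{2k}.$$
The Cauchy–Schwarz inequality now gives (13).

**Conclusion.** By (G1), $\sum_b\Pr(O_b(\lambda))\le1$ for each $\lambda$. Combine (11), (12) and (13), and sum over $b$. The expected number of relevant bases is at most
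$$1+2\Big(\frac{\sqrt k}{2r}\cdot4\rho\cdot\frac{6N^3}\sigma\Big)^k\le\Big(\frac{C\rho N^{10}}{\sigma^2}\Big)^k.\qquad∎$$

### 4.3 Proof of Theorem 3

**Counting.** Choose a $k\times k$ submatrix of $R$ with largest absolute determinant. This takes $N^{O(k)}$ operations. Let $V_0$ have the corresponding $k$ rows of $R$ as its columns. By Cramer's rule, every row of $R$ is a combination of these rows with coefficients in $[-1,1]$. Hence
$$R^\top x\in V_0[-1,1]^k\qquad\text{for all }x\in\Delta_m.$$
Now (G2) and Theorem 11 with $\rho=1$ give the bound on the number of equilibria.

**Listing.** Given a basis, one can test whether it supports an equilibrium by solving two linear systems and checking inequalities. If some $|A_{ij}|>5N$, test all bases. This case has probability at most $4^{-N}$, so its expected cost is polynomial.

Otherwise, put $V=[\,V_0\ \ e_1\,]$ and $\rho=10N$. By (G2), it suffices to list and test the bases that are relevant for $V$ and $\rho$. Consider the polyhedron
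$$P=\{(y,u):y\in\Delta_n,\ Ay\le u\mathbf 1\}.$$
Since $A$ is generic, $P$ is simple. Each vertex corresponds to a basis, formed by its tight rows and the support of $y$. By linear programming duality, the bases optimal for $c$ are exactly the vertices that minimize $u-c^\top y$ over $P$.

We search the graph of $P$, restricted to the relevant vertices. Three facts make this work.

*A relevant vertex is known.* Since all $|A_{ij}|\le5N$, the vertex with $y=e_1$ is optimal for $c=10Ne_1$.

*Relevance can be tested in $N^{O(k)}$ operations.* For a vertex $b$, the equalities in (10) determine $x$ and $w$ as affine functions of $\lambda$. So the set $\Lambda_b$ of parameters in $[-\rho,\rho]^{k+1}$ for which $b$ is optimal is a polytope defined by $O(N)$ inequalities. To test whether it is nonempty, try all choices of $k+1$ tight inequalities.

*The relevant vertices induce a connected graph.* The closed sets $\Lambda_b$ cover the parameter box. The vertices optimal for a given $\lambda$ are the vertices of a bounded face of $P$, whose graph is connected. A partition of the relevant vertices into two nonempty sets with no edge between them would thus split the box into two disjoint nonempty closed sets. This is impossible.

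Each vertex has at most $n$ neighbours, which are found by pivoting. Breadth-first search therefore lists all relevant bases at a cost of $N^{O(k)}$ operations each. By Theorem 11, the expected total cost is
$$N^{O(k)}\big(10CN^{11}/\sigma^2\big)^{k+1}=(N/\sigma)^{O(k)}.\qquad∎$$

### 4.4 The exponent must be linear in the rank

Let $N=kd$. Let $\bar A$ and $\bar B$ be block diagonal, each with $k$ identical $d\times d$ blocks, whose entries are
$$a_{ij}=\frac12+\frac{2j^2-(i-j)^2}{10d^2},\qquad b_{ij}=-\frac12+\frac{2i^2-(i-j)^2}{10d^2}.$$
These blocks are shifted and scaled versions of an example in [KT]. Since $a_{ij}+b_{ij}=4ij/(10d^2)$, the matrix $R=\bar A+\bar B$ has rank $k$.

Let $I$ contain one index from each block. The systems $\bar A_{II}y=\mathbf 1$ and $\bar B_{II}^\top x=-\mathbf 1$ are diagonal, and their solutions have coordinates in $[1,4]$. Against these vectors, every strategy outside $I$ is worse than the strategies in $I$ by at least $1/(10d^2)$. After normalization, $(x,y)$ is therefore an equilibrium with supports $(I,I)$.

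If all payoffs change by at most $\varepsilon$, with $k\varepsilon$ small, then these solutions and payoff differences change by $O(k\varepsilon)$. Take $\sigma=N^{-3}$. With probability $1-o(1)$ as $N\to\infty$, all perturbations are at most $\varepsilon=N^{-3}\log N$, and $k\varepsilon=o(d^{-2})$. In that case all $d^k$ equilibria persist. The expected number of equilibria is thus at least $(1-o(1))(N/k)^k$.
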